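\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathtools,thmtools,thm-restate}
\usepackage[shortlabels]{enumitem}
\setlist{topsep=0.5ex,itemsep=0ex,parsep=0.25ex}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GF}{\mathbb{F}_2}
\newcommand{\co}[1]{\overline{#1}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rad}{rad}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\emptyset}{\varnothing}
\renewcommand{\epsilon}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}

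\begin{document}

\title{\bf\Large Treewidth, Map Graphs and Approximation Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The map graph of a plane graph records which faces share a vertex. We show that, to determine treewidth within a factor of $1+\epsilon$, it is enough to examine the parts of the graph that are bounded by $\OO(1/\epsilon)$ shortest walks in the corresponding metric. This gives a polynomial-time approximation scheme for the treewidth of planar graphs, improving the ratio $3/2$ that follows from the 1994 branchwidth algorithm of Seymour and Thomas. Combining our tools with the Graph Minor Structure Theorem, we obtain a polynomial-time approximation scheme for treewidth in every proper minor-closed class. Both algorithms are deterministic and output a tree-decomposition.
\end{abstract}

\section{Introduction}

This paper asks how accurately the treewidth of a planar graph can be computed in polynomial time. Many algorithms take time exponential in the width of a given tree-decomposition, so a constant factor in the width matters. The question has an algorithmic side and a structural side, which we discuss in turn. Undefined terms are explained in Sections~\ref{SecPrelim} and~\ref{SecTools}.

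\subsection{Theme \#1: Approximating Treewidth}

Computing treewidth is NP-hard~\cite{ACP87}. Bonnet~\cite{Bonnet25} showed that it has no polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$, and the Small Set Expansion Conjecture implies that every constant ratio is hard to achieve~\cite{WAPL14}. The complexity of the problem on planar graphs is one of the oldest questions about treewidth; see~\cite{Bodlaender93}.

Seymour and Thomas~\cite{ST94} showed that the branchwidth of a planar graph can be computed in polynomial time. Branchwidth determines treewidth within a factor of essentially $3/2$~\cite{RSX}, and this factor is attained by planar graphs~\cite{GMUT12}. As far as we know, no better ratio has been obtained for planar graphs. Our first result says that every ratio greater than $1$ is achievable.

\begin{restatable}{thm}{PlanarScheme}\label{PlanarPTAS}
There is an algorithm that, given $\epsilon\in(0,1]$ and an $n$-vertex planar graph $G$, computes a tree-decomposition of $G$ of width at most $(1+\epsilon)\tw(G)$ in time $f(\epsilon)\,n^{\OO(1/\epsilon)}$, for some function $f$.
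\end{restatable}

Demaine, Hajiaghayi, Nishimura, Ragde and Thilikos~\cite{DHNRT04} extended the ratio $3/2$ to graphs that exclude a single-crossing graph as a minor. For an arbitrary excluded minor $H$, Feige, Hajiaghayi and Lee~\cite{FHL08} obtained a constant ratio that grows with $H$. We remove this dependence.

\begin{restatable}{thm}{MinorScheme}\label{MinorPTAS}
For every graph $H$ and every $\epsilon>0$, there is a polynomial-time algorithm that, given an $H$-minor-free graph $G$, computes a tree-decomposition of $G$ of width at most $(1+\epsilon)\tw(G)$.
\end{restatable}

Together with Bonnet's theorem, this shows that if $\mathrm{P}\neq\mathrm{NP}$, then treewidth has a polynomial-time approximation scheme on a minor-closed class if and only if the class is proper. We make no claim about computing the treewidth of planar graphs exactly.

\subsection{Theme \#2: Map Graphs}

The \defn{map graph} $M_G$ of a plane graph $G$ has a vertex for each face, and two faces are adjacent when they have a common vertex. Our starting point is the work of Hickingbotham, Illingworth, Mohar and Wood~\cite{HIMW24}, who used distance in the map graph to control treewidth from both sides. Building on~\cite{RSIII}, they showed that $\tw(G)\leq 3\rad(M_G)+3$; in effect, each bag follows three shortest walks in the map graph. For a circular drawing, they showed that large radius yields an explicit witness that the crossing graph has large treewidth. Their two bounds differ by a factor of $12$. The usual witnesses in planar graphs also lose a constant factor. For example, Cames van Batenburg et al.~\cite{CCJPRR26} recently proved that planar graphs with no $(t\times t)$-grid minor have treewidth at most $4t+4$.

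We show that the loss almost disappears if three shortest walks are replaced by a large constant number of them. Roughly speaking, an \defn{$m$-polygon} is a set of edges enclosed by at most $m$ walks from a fixed system of shortest walks. There are only $n^{\OO(m)}$ such sets. A \defn{refuge} is a consistent way of declaring some polygons to be unimportant. It resembles a haven~\cite{ST93} or a tangle~\cite{RSX}, but it only has to account for polygons.

\begin{restatable}{thm}{PolygonDuality}\label{Duality}
Let $G$ be a connected plane graph with at least one edge. Let $q\geq4$ and $k\geq q^2$ be integers, and let $\ell\coloneqq\ceil{k/q}$. If the family of $18q$-polygons has a $(k+12\ell,3\ell)$-refuge, then $\tw(G)\geq k$. Otherwise, $\tw(G)<k+18\ell$.
\end{restatable}

The proof draws on several earlier ideas. Bags in planar graphs were described by curves in~\cite{BMT03}. Replacing short pieces of a curve by shortest paths is Birkhoff's curve-shortening process~\cite{Birkhoff17}. The shortened curves may cross, so we work modulo $2$, and afterwards recover a tree-decomposition by uncrossing, as in the proofs of treewidth duality~\cite{ST93,LMT10}. The main new step is to show that a refuge, although defined on polynomially many sets, gives a consistent rule for all sets with small boundary.

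The two halves of Theorem~\ref{Duality} are proved in Section~\ref{SecTools}. We apply them to planar graphs in Section~\ref{SecPlanar} and to minor-closed classes in Section~\ref{SecMinor}. Only the last section uses the Graph Minor Structure Theorem.

\section{Preliminaries}\label{SecPrelim}

\subsection{Graph Basics}

Graphs are finite and simple, except that radial graphs may have parallel edges. A \defn{tree-decomposition} of $G$ assigns a \defn{bag} $B_t\subseteq V(G)$ to each node $t$ of a tree, so that each edge of $G$ has both ends in some bag, and the nodes whose bags contain a given vertex form a non-empty subtree. It is a \defn{path-decomposition} if the tree is a path. Its \defn{width} is the largest size of a bag minus $1$, and the \defn{treewidth} $\tw(G)$ is the least possible width.

Let $E\coloneqq E(G)$. For $X\subseteq E$, let $\co X\coloneqq E\setminus X$, and let $V(X)$ be the set of ends of edges in $X$. The \defn{boundary} of $X$ is $\partial X\coloneqq V(X)\cap V(\co X)$. We write $X+Y$ for symmetric difference, and so regard sets as vectors over $\GF$. Every Boolean combination of $X$ and $Y$ has its boundary inside $\partial X\cup\partial Y$. Moreover,
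\begin{equation}\label{eqCap}
\partial(A\cap X)\subseteq\partial X\cup\bigl(\partial A\setminus V(\co X)\bigr),
\end{equation}
since a vertex of $\partial(A\cap X)\setminus\partial X$ has all its edges in $X$.

For $U\subseteq V(G)$, a \defn{$U$-bridge} is either a single edge with both ends in $U$, or the set of all edges with an end in a given component of $G-U$. Each edge is in exactly one $U$-bridge, and every union of $U$-bridges has its boundary inside $U$.

\subsection{Graphs on Surfaces}\label{SecSurfaces}

See~\cite{MT01} for background on embeddings. Let $G$ be a connected graph with at least one edge, cellularly embedded in a surface of Euler genus $g$. For planar graphs, take $g=0$ and ignore the map $\eta$ below.

A \defn{corner} is the angle between two consecutive edges at a vertex. The \defn{radial graph} $R$ has a node for each vertex and each face of $G$. Its edges are the corners, each of which joins its vertex to its face. The distance between two faces in $R$ is twice their distance in the map graph. We work in $R$ so that walks may also end at vertices.

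For $X\subseteq E$, let $dX$ be the set of corners that lie between an edge of $X$ and an edge of $\co X$. The map $d$ is linear, and the vertices of $G$ incident with $dX$ are exactly those in $\partial X$. As $G$ is connected, $dX=dY$ if and only if $Y\in\{X,\co X\}$.

A set of corners is \defn{even} if every node of $R$ has even degree in it. Going once around a vertex or a face shows that $dX$ is even. Each corner is incident with exactly one vertex of $G$, so
\begin{equation}\label{eqHalf}
\abs{\partial X\cup\partial Y}\leq\tfrac12\abs{dX\cup dY}.
\end{equation}
The graph $R$ is connected and has $2\abs{E}$ edges. By Euler's formula, the even sets form a space of dimension $\abs{E}-1+g$, while the image of $d$ has dimension $\abs{E}-1$. Hence Gaussian elimination gives a linear map $\eta$ from sets of corners to $\GF^g$ such that
\begin{equation}\label{eqEta}
\text{an even set $D$ equals $dX$ for some $X\subseteq E$ if and only if $\eta(D)=0$.}
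\end{equation}

For a walk $P$ in $R$, let $[P]$ be the set of corners that $P$ uses an odd number of times. The \defn{type} of $P$ consists of its unordered pair of ends together with $\eta([P])$. Fix any shortest walk of each type that occurs. These can be found by breadth-first search on $V(R)\times\GF^g$, as in~\cite{EN11}. The fixed walks and the walks of length $1$ are called \defn{geodesics}. Let $\widehat P\coloneqq P$ if $P$ has length $1$, and otherwise let $\widehat P$ be the fixed walk of the same type as $P$. Thus $\widehat P$ is no longer than $P$.

\section{Tools}\label{SecTools}

We first define the two objects in Theorem~\ref{Duality}. A \defn{family} in a graph $G$ is a collection $\FF$ of subsets of $E=E(G)$ that is closed under complements and contains $\emptyset$ and every one-edge set. A \defn{$(p,s)$-refuge} of $\FF$ is a collection $\II\subseteq\FF$ such that:
\begin{enumerate}[(R1)]
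\item $E\notin\II$;
\item $\{e\}\in\II$ for every $e\in E$;
\item if $X\in\FF$ and $\abs{\partial X}\leq s$, then $X\in\II$ or $\co X\in\II$; and
\item if $X,Y\in\II$ and $X+Y\in\FF$ and $\abs{\partial X\cup\partial Y}\leq p$, then $X+Y\in\II$.
\end{enumerate}
A refuge remains a refuge when $p$ or $s$ is decreased.

For an embedded graph as in Section~\ref{SecSurfaces}, a set $X\subseteq E$ is an \defn{$m$-polygon} if $dX$ is a sum of at most $m$ sets $[P]$, where each $P$ is a geodesic. For $m\geq4$, the $m$-polygons form a family $\FF_m$. For fixed $g$ and $n\coloneqq\abs{V(G)}$, there are $\OO(n^2)$ geodesics, so $\FF_m$ can be listed in time $n^{\OO(m)}$.

Section~\ref{SecUpper} shows that in any graph, a family with no refuge leads to a tree-decomposition. Section~\ref{SecLower} shows that in an embedded graph, a refuge of the polygons forces large treewidth.

\subsection{Families without Refuges}\label{SecUpper}

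\begin{thm}\label{Upper}
There is an algorithm that, given a graph $G$ without isolated vertices, a family $\FF$ in $G$, and integers $s\geq2$ and $p\geq4s$, outputs either a $(p,s)$-refuge of $\FF$ or a tree-decomposition of $G$ with bags of size at most $p+2s$. Its running time is polynomial in $\abs{V(G)}+\abs{\FF}$.
\end{thm}

Let $K\coloneqq p+2s$. A \defn{certificate} for $X\subseteq E$ consists of a set $X^*$ with $X\subseteq X^*\subseteq E$, and a tree-decomposition of the graph $(V(X^*),X^*)$ in which every bag has size at most $K$ and some bag contains $\partial X^*$. It also certifies every subset of $X$. Our aim is to certify $E$. We always contract tree edges for which one bag contains the other, so that a certificate has at most $\abs{V(G)}$ bags.

The next lemma is the uncrossing step. It is an algorithmic form of the arguments in~\cite{ST93,LMT10}; a similar use of Menger's theorem appears in~\cite{KL23}.

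\begin{lem}\label{Merge}
Given certificates for $X$ and $Y$, where $\abs{\partial X\cup\partial Y}\leq K$, a certificate for $X\cup Y$ can be computed in polynomial time.
\end{lem}

\begin{proof}
We maintain disjoint sets $A\subseteq X^*$ and $B\subseteq Y^*$ with $X\cup Y\subseteq A\cup B$ and $\abs{\partial A\cup\partial B}\leq K$. Start with $A\coloneqq X$ and $B\coloneqq Y\setminus X$.

Let $F\coloneqq(V(X^*),X^*\setminus A)$. Suppose that $F$ does not contain $\abs{\partial A}$ disjoint paths from $\partial A$ to $\partial X^*$, where one-vertex paths are allowed. By Menger's theorem, we can find a set $S$ with $\abs{S}<\abs{\partial A}$ that meets all such paths. Let $N$ be the set of vertices reachable from $\partial A\setminus S$ in $F-S$. Let $A'$ consist of $A$ and the edges of $F$ with an end in $N$. A vertex $v\in\partial A'\setminus S$ would lie in $N$. All its edges in $X^*$ would then be in $A'$, giving $v\in\partial X^*$, contrary to the choice of $S$. So $\partial A'\subseteq S$.

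Let $B'\coloneqq B\setminus A'$. A vertex of $\partial B'\setminus\partial A'$ has no edge in $A'$, so it lies in $\partial B\setminus\partial A$. Hence
\[
\abs{\partial A'\cup\partial B'}\leq\abs{S}+\abs{\partial B\setminus\partial A}<\abs{\partial A\cup\partial B}.
\]
Replace $(A,B)$ by $(A',B')$. Apply the symmetric step to $B$ and $Y^*$ whenever possible. After at most $\abs{V(G)}$ replacements, the disjoint paths exist for both $A$ and $B$.

Consider the paths for $A$. Each meets $V(A)$ only in its first vertex, since any later vertex in $V(A)$ would be in $\partial A$ and so would start another path. In every bag of the certificate for $X$, replace each vertex of a path by the first vertex of that path, and then delete all vertices outside $V(A)$. This gives a tree-decomposition of $(V(A),A)$ with bags of size at most $K$. The bag that contained $\partial X^*$ now contains $\partial A$. Do the same for $B$, and join these two bags to a new bag $\partial A\cup\partial B$. Since $V(A)\cap V(B)\subseteq\partial A\cap\partial B$ and $\partial(A\cup B)\subseteq\partial A\cup\partial B$, the result certifies $A\cup B$.
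\end{proof}

The proof of Theorem~\ref{Upper} repeatedly locates a part of the graph that the family cannot split. Its boundary is kept small by the halving argument known from recursive understanding~\cite{KT11,CCHPP16}.

\begin{proof}[Proof of Theorem~\ref{Upper}]
We maintain a set $U\subseteq V(G)$ and a certificate for every $U$-bridge. Initially $U=V(G)$ and the bridges are single edges.

\begin{claim}\label{Free}
If $\abs{\partial X\cup(U\cap V(X))}\leq K$, then $X$ can be certified in polynomial time.
\end{claim}

\begin{proof}
The intersection of $X$ with each $U$-bridge is already certified. Every union of these intersections has its boundary inside $\partial X\cup(U\cap V(X))$. So Lemma~\ref{Merge} combines them one at a time.
\end{proof}

If $\abs{U}\leq K$, then Claim~\ref{Free} certifies $E$ and we are done. Otherwise we perform the following round, which either finds a refuge or decreases $\abs{U}$.

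Call $A\subseteq E$ \defn{heavy} if $\abs{U\cap V(A)}>2s$. A \defn{target} is a heavy set $A$ with $\abs{\partial A}\leq2s$. Start with the target $A\coloneqq E$. Suppose that $X\in\FF$ and $\abs{\partial X}\leq s$, and that both $A\cap X$ and $A\cap\co X$ are heavy. The sets $\partial A\setminus V(\co X)$ and $\partial A\setminus V(X)$ are disjoint, so one has size at most $s$. By~\eqref{eqCap}, one of $A\cap X$ and $A\cap\co X$ is a target. It is a proper subset of $A$, and we replace $A$ by it. Repeat until no such $X$ exists.

Let $\II$ consist of those $X\in\FF$ for which $\abs{\partial X}\leq s$ and $A\cap X$ is not heavy. Then (R2) and (R3) hold. For each $X\in\II$, Claim~\ref{Free} certifies $A\cap X$, since $3s+2s\leq K$. Now, whenever $X,Y\in\II$ violate (R4), add $X+Y$ to $\II$. In this situation,
\[
\abs{\partial(A\cap X)\cup\partial(A\cap Y)}\leq\abs{\partial A}+\abs{\partial X\cup\partial Y}\leq K.
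\]
So Lemma~\ref{Merge} certifies $A\cap(X\cup Y)$, and hence its subset $A\cap(X+Y)$. After at most $\abs{\FF}$ additions, (R4) holds and $A\cap X$ is certified for every $X\in\II$.

If $E\notin\II$, output the refuge $\II$. Otherwise $A$ is certified. Let $U'\coloneqq(U\setminus V(A))\cup\partial A$. Since $A$ is a target, $\abs{U'}<\abs{U}$. As $\partial A\subseteq U'$, each $U'$-bridge is contained in $A$ or disjoint from $A$. In the second case it is a single edge, or it arises from a component of $G-U'$ that avoids $V(A)$ and therefore avoids $U$. Either way it is contained in a $U$-bridge. So every $U'$-bridge is certified, and we replace $U$ by $U'$.

There are at most $\abs{V(G)}$ rounds, and each takes polynomial time.
\end{proof}

\subsection{Families with Refuges}\label{SecLower}

The following theorem is the heart of the paper.

\begin{thm}\label{Lower}
Let $G$ be a connected graph with at least one edge, cellularly embedded in a surface of Euler genus $g$. Let $k,q,\ell$ be positive integers with $\ell\geq q\geq\max\{g,4\}$ and $k\leq q\ell$. If $\FF_{18q}$ has a $(k+3\ell,3\ell)$-refuge, then $\tw(G)\geq k$.
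\end{thm}

We begin with some counting. Regard a set $D$ of corners as a subgraph of $R$ without isolated nodes, and let
\[
\XX(D)\coloneqq\{X\subseteq E\colon dX\subseteq D\}.
\]
This collection is closed under unions and complements. Its minimal non-empty members, the \defn{regions} of $D$, partition $E$ and form a basis of $\XX(D)$. Let $\rho(D)$ be the number of regions. Deleting a corner from $D$ imposes one linear condition, so $\rho(D)$ stays the same or drops by $1$.

A \defn{net} is a union of sets of the form $dX$. Every node of a net has degree at least $2$. Let $B$ be a set of nodes of a net $D$ that includes every node of degree at least $3$ and meets every component. Then $B$ divides $D$ into $\frac12\sum_{b\in B}\deg_D(b)$ \defn{pieces}. Each piece is a path or cycle, which we regard as a walk with its ends in $B$. We call $B$ a \defn{cutting} if every piece has length at most $\ell$.

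\begin{lem}\label{Nets}
Let $D$ be a net incident with at most $k$ vertices of $G$, and let $\mu$ be the dimension of its cycle space. Then $\mu\leq\rho(D)-1+g$ and $\abs{D}\leq2k+2\mu$, and $D$ has a cutting with at most $3\mu+\abs{D}/\ell$ pieces.
\end{lem}

\begin{proof}
By~\eqref{eqEta}, the kernel of $\eta$ on the cycle space of $D$ is $d(\XX(D))$, which has dimension $\rho(D)-1$. This gives the first inequality. If $D$ has $c$ components, then
\[
\sum_{x\in V(D)}(\deg_D(x)-2)=2(\mu-c),
\]
and every term is non-negative. Since $\abs{D}$ is the sum of the degrees of at most $k$ nodes, $\abs{D}\leq2k+2\mu$.

Cut $D$ at each node of degree at least $3$, and at one node of each component that is a cycle. Since $j\leq3(j-2)$ for $j\geq3$, this gives at most $3(\mu-c)+c\leq3\mu$ pieces. At most $\abs{D}/\ell$ further cuts bring every length down to at most $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lower}]
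Let $\II$ be the refuge. By (R1) and (R4),
\begin{equation}\label{eqUnique}
\text{if $X,Y\in\II$ and $dX=dY$ and $\abs{\partial X}\leq3\ell$, then $X=Y$.}
\end{equation}
We will label each $X\subseteq E$ with $\abs{\partial X}\leq k$ as good or bad. We first do this when $dX$ has few regions, by comparing $X$ with a polygon, and then extend the labelling by induction.

Call a walk in $R$ \defn{short} if its length is between $1$ and $\ell$. Suppose that $P$, $Q$ and their concatenation $PQ$ are short. The set $[\widehat P]+[\widehat Q]+[\widehat{PQ}]$ is even, lies in the kernel of $\eta$, and has size at most $2\ell$. By~\eqref{eqHalf} and~\eqref{eqEta}, it equals $dT$ for two complementary $3$-polygons $T$, each with $\abs{\partial T}\leq\ell$. By (R3) and~\eqref{eqUnique}, exactly one of them is in $\II$. Denote it by $T(P,Q)$.

The next claim chooses an inside for the closed walk formed by $P$ and $\widehat P$.

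\begin{claim}\label{Lens}
There are sets $\Lambda(P)\subseteq E$, one for each short walk $P$, such that $\Lambda(P)=\emptyset$ if $P$ has length $1$, reversing $P$ does not change $\Lambda(P)$, and $d\Lambda(P)=[P]+[\widehat P]$. Moreover, whenever $P$, $Q$ and $PQ$ are short,
\begin{equation}\label{eqLens}
\Lambda(PQ)=\Lambda(P)+\Lambda(Q)+T(P,Q).
\end{equation}
\end{claim}

\begin{proof}
If $P_1P_2P_3$ is short and each $P_i$ has positive length, then
\begin{equation}\label{eqFlip}
T(P_1,P_2)+T(P_1P_2,P_3)=T(P_2,P_3)+T(P_1,P_2P_3).
\end{equation}
Indeed, $d$ maps both sides to $[\widehat{P_1}]+[\widehat{P_2}]+[\widehat{P_3}]+[\widehat{P_1P_2P_3}]$. So both sides are $4$-polygons. They have boundary of size at most $2\ell$ and are in $\II$ by (R4). Hence they are equal by~\eqref{eqUnique}.

For a single corner $a$, define $\Lambda(a)\coloneqq\emptyset$ and $\Lambda(Pa)\coloneqq\Lambda(P)+T(P,a)$. This gives~\eqref{eqLens} when $Q$ has length $1$. If $Q=Q'a$, then by induction and~\eqref{eqFlip},
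\begin{align*}
\Lambda(PQ)&=\Lambda(P)+\Lambda(Q')+T(P,Q')+T(PQ',a)\\
&=\Lambda(P)+\Lambda(Q')+T(Q',a)+T(P,Q)\\
&=\Lambda(P)+\Lambda(Q)+T(P,Q).
\end{align*}
The other two properties follow from~\eqref{eqLens} by induction on length, using the definition of $T(P,Q)$ and the fact that $T(Q^{-1},P^{-1})=T(P,Q)$.
\end{proof}

Call a set $D$ of corners \defn{narrow} if it is incident with at most $k$ vertices of $G$, and \defn{tame} if it is narrow and $\rho(D)\leq q+1$. Both properties pass to subsets. For a tame net $D$, Lemma~\ref{Nets} gives $\mu\leq2q$ and $\abs{D}\leq2k+4q\leq3q\ell$. So $D$ has a cutting with at most $9q$ pieces.

Let $B$ be a cutting of a tame net $D$ with at most $18q$ pieces, and let $X\in\XX(D)$. Since $dX$ is even, each piece is contained in $dX$ or shares no corner with it. Summing over the pieces contained in $dX$, define
\[
X^B\coloneqq X+\sum_{P\subseteq dX}\Lambda(P),\qquad\text{so that}\qquad dX^B=\sum_{P\subseteq dX}[\widehat P].
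\]
The map $X\mapsto X^B$ is linear on $\XX(D)$, fixes $E$, and takes values in $\FF_{18q}$. The geodesics $\widehat P$, taken over all pieces of $D$, have total length at most $\abs{D}$. So by~\eqref{eqHalf}, for all $X,Y\in\XX(D)$,
\begin{equation}\label{eqShort}
\abs{\partial X^B\cup\partial Y^B}\leq\tfrac12\abs{D}\leq k+2\ell.
\end{equation}
The nodes of $B$ that lie on $dX$ form a cutting of $dX$. This cutting has no more pieces than $B$ and defines the same set $X^B$.

When $dX$ is tame, choose a cutting $B$ of $dX$ with at most $9q$ pieces. Call $X$ \defn{good} if $X^B\in\II$, and \defn{bad} otherwise. Say that a narrow set $D$ is \defn{coherent} if every member of $\XX(D)$ has been labelled and the good members form a subspace.

\begin{claim}\label{Tame}
The label of $X$ does not depend on $B$, and every tame set is coherent.
\end{claim}

\begin{proof}
The union of two cuttings of $dX$, each with at most $9q$ pieces, is a cutting with at most $18q$ pieces. It is obtained from either of them by adding one node at a time. Each addition splits a piece $PQ$ into $P$ and $Q$. By~\eqref{eqLens}, this adds $T(P,Q)$ to $X^B$. Now $T(P,Q)\in\II$ and $\abs{\partial T(P,Q)}\leq\ell$. So by~\eqref{eqShort} and (R4), the old set is in $\II$ if and only if the new one is. This proves the first statement.

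By (R1) and (R3), $\emptyset$ is good. Let $D$ be tame and let $X,Y\in\XX(D)$ be good. Choose a cutting $B$ of the tame net $dX\cup dY$ with at most $9q$ pieces. Then $X^B,Y^B\in\II$. By~\eqref{eqShort} and (R4), $(X+Y)^B=X^B+Y^B\in\II$. So $X+Y$ is good.
\end{proof}

A \defn{circuit} is an inclusion-minimal non-empty set of the form $dX$. A circuit has exactly two regions, so every narrow circuit is tame.

\begin{claim}\label{Circuit}
If $D$ is narrow and $\rho(D)\geq q$, then there is a good set $S$ such that $dS$ is a circuit contained in $D$.
\end{claim}

\begin{proof}
Let $X_1,\dots,X_\rho$ be the regions of $D$. The net $D'\coloneqq\bigcup_i dX_i$ has the same regions, and each corner is in at most two of the sets $dX_i$. By Lemma~\ref{Nets}, for some $i$,
\[
\abs{dX_i}\leq\frac{2\abs{D'}}{\rho}\leq\frac{4k+4\rho+4g}{\rho}\leq4\ell+8\leq6\ell.
\]
As $\rho\geq2$, the set $dX_i$ is non-empty, so it contains a circuit $dS$. Let $B$ be a cutting of $dS$ with at most $9q$ pieces. The polygons $S^B$ and $(\co S)^B$ are complementary, and their boundary has size at most $3\ell$ by~\eqref{eqShort}. By (R3), one of $S$ and $\co S$ is good.
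\end{proof}

\begin{claim}\label{Extend}
The labelling extends to all $X$ with $dX$ narrow, in such a way that every narrow set is coherent.
\end{claim}

\begin{proof}
Consider the narrow sets $D$ in order of size. By Claim~\ref{Tame}, we may assume that $D$ is not tame, so $\rho(D)\geq q+2$. Every proper subset of $D$ is coherent, and the sets $X$ with $dX=D$, if there are any, have not yet been labelled.

Choose $S$ by Claim~\ref{Circuit}, and fix a corner $a\in dS$. Let $\JJ_0$ be the subspace of good sets in $\XX(D-a)$, and let $\JJ$ be the span of $\JJ_0$ and $S$. Then $\JJ\cap\XX(D-a)=\JJ_0$. Label each $X$ with $dX=D$ good if $X\in\JJ$, and bad otherwise. To prove that $D$ is coherent, it remains to show for each $b\in D$ and each $X\in\XX(D-b)$ that $X\in\JJ$ if and only if $X$ is good.

First suppose that $b\notin dS$. Choose $X'\in\{X,X+S\}$ with $a\notin dX'$. Then
\[
X\in\JJ\iff X'\in\JJ_0\iff X'\text{ is good}\iff X\text{ is good}.
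\]
The last step holds because $D-b$ is coherent and contains both $dX$ and $dS$.

Now suppose that $b\in dS$. Since $\rho(D\setminus\{a,b\})\geq q$, Claim~\ref{Circuit} gives a good set $S'$ such that $dS'$ is a circuit in $D\setminus\{a,b\}$. In particular, $S'\in\JJ_0$. Since $dS$ is a circuit and $a\notin dS'$, there is a corner $c\in dS'\setminus dS$. Choose $X'\in\{X,X+S'\}$ with $c\notin dX'$. Then
\[
X\in\JJ\iff X'\in\JJ\iff X'\text{ is good}\iff X\text{ is good}.
\]
The middle step is the first case with $c$ in place of $b$. The last step holds because $D-b$ is coherent and contains both $dX$ and $dS'$.
\end{proof}

To finish, suppose that $G$ has a tree-decomposition with bags of size at most $k$. For each edge $e$, the set $d\{e\}$ is narrow and has at most four corners. So it has at most five regions and is tame. Cutting it at every node gives $\{e\}^B=\{e\}$, so $\{e\}$ is good by (R2).

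Root the tree, and assign each edge of $G$ to one node whose bag contains its ends. Let $E_t$ be the set of edges assigned to $t$ or its descendants. Then $E_t$ is the disjoint union of some one-edge sets and the sets $E_{t'}$ for the children $t'$ of $t$. Each of these sets has its boundary inside the bag of $t$, so they all lie in $\XX(D)$ for a single narrow set $D$. By Claim~\ref{Extend} and induction, every $E_t$ is good. In particular, $E$ is good. But $E^B=E$, which contradicts (R1).
\end{proof}

\section{Treewidth of Planar Graphs}\label{SecPlanar}

Our results on planar graphs now follow quickly.

\PolygonDuality*

\begin{proof}
We have $\ell\geq q$ and $k\leq q\ell$. The first statement follows from Theorem~\ref{Lower} with $g=0$. The second follows from Theorem~\ref{Upper} with $p=k+12\ell$ and $s=3\ell$.
\end{proof}

\PlanarScheme*

\begin{proof}
We may assume that $G$ is connected. Let $w\coloneqq\tw(G)$ and $q\coloneqq\ceil{36/\epsilon}$. Bodlaender's algorithm~\cite{Bodlaender96} decides in time $f(\epsilon)\,n$ whether $w<q^2$, and if so finds an optimal tree-decomposition. So assume that $w\geq q^2$.

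Embed $G$ in the sphere and list $\FF_{18q}$. For $k=q^2,q^2+1,\dots$, let $\ell\coloneqq\ceil{k/q}$ and run the algorithm of Theorem~\ref{Upper} with $p=k+12\ell$ and $s=3\ell$. Stop when it returns a tree-decomposition. By Theorem~\ref{Duality}, this happens for some $k\leq w+1$. Then $\ell\leq w/q+1\leq2w/q$, so the width is at most
\[
k+18\ell-1\leq w+36w/q\leq(1+\epsilon)w.
\]
Each run takes time $n^{\OO(q)}$.
\end{proof}

\section{Treewidth in Minor-Closed Classes}\label{SecMinor}

To prove Theorem~\ref{MinorPTAS}, we show that a refuge found by our algorithm comes with a well-linked set. The structure theorem provides a surface for that set, and we transfer the refuge to a graph on this surface.

\subsection{Locating a Refuge}

A set $W\subseteq V(G)$ is \defn{$\theta$-linked} if $\abs{W}=3\theta-2$ and every separation of $G$ of order $j<\theta$ has a side that contains at most $j$ vertices of $W$. These sides are the small sides of a tangle of order $\theta$. For fixed $\theta$, one can test this property in polynomial time, and find a violating separation if it fails, by applying Menger's theorem to all pairs of subsets of $W$. Call $X\subseteq E(G)$ \defn{$W$-small} if $\abs{\partial X}<\theta$ and $\abs{W\cap V(X)}<\theta$.

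\begin{lem}\label{Locate}
Fix $\theta\geq1$, and suppose that $s\geq2\theta$ in Theorem~\ref{Upper}. Then the algorithm can be modified so that any refuge it outputs contains every $W$-small member of $\FF$, for some $\theta$-linked set $W$.
\end{lem}

\begin{proof}
We give further ways to shrink the target $A$ during a round. If $\abs{U\cap V(A)}\leq4s$ at any point, then Claim~\ref{Free} certifies $A$, since $6s\leq K$, and the round ends with $U$ replaced by $U'$ as before. So assume that $\abs{U\cap V(A)}>4s$.

If $\abs{\partial A}<3\theta-2$, then deleting any edge from $A$ gives a smaller target. Otherwise choose $W\subseteq\partial A$ of size $3\theta-2$. By~\eqref{eqCap}, if $\abs{W\cap V(\co X)}>\abs{\partial X}$, then $\abs{\partial(A\cap X)}<\abs{\partial A}$. In that case $A\cap X$ is a smaller target provided that it is heavy. We use this observation twice.

Suppose that $W$ is not $\theta$-linked. Take a separation of order $j$ with more than $j$ vertices of $W$ on each side, and let $X$ and $\co X$ be the edge sets of its sides. The separator contains $\partial X$. A vertex that is isolated in one side belongs to the separator but not to $\partial X$. Hence $V(X)$ and $V(\co X)$ each contain more than $\abs{\partial X}$ vertices of $W$. One of $A\cap X$ and $A\cap\co X$ is heavy, and is therefore a smaller target.

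Suppose that $X\in\FF$ is $W$-small and $A\cap X$ is heavy. Then $\abs{W\cap V(\co X)}\geq2\theta-1>\abs{\partial X}$, so $A\cap X$ is a smaller target.

Apply these steps and the original shrinking step until none applies, choosing $W$ afresh whenever $A$ changes. At the end, $W$ is $\theta$-linked, and every $W$-small member of $\FF$ is placed in $\II$.
\end{proof}

\subsection{Passing to a Surface}

We use the local form of the structure theorem of Robertson and Seymour~\cite{RSXVI}, in the language of near-embeddings~\cite{DKMW12}. The algorithm is due to Grohe, Kawarabayashi and Reed~\cite{GKR13}.

\begin{thm}[\cite{RSXVI,DKMW12,GKR13}]\label{Structure}
For every graph $H$ there are integers $\alpha\geq3$ and $\theta\geq3\alpha+2$, and a polynomial-time algorithm with the following property. Given an $H$-minor-free graph $G$ and a $\theta$-linked set $W$, it computes a set $Z$ of at most $\alpha$ vertices and edge-disjoint subgraphs $G_0,\dots,G_r$ with union $G-Z$, together with the objects below, where $\Omega_i\coloneqq V(G_i)\cap V(G_0)$.
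\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Every vertex of $G-Z$ outside $G_0$ is in exactly one $G_i$.
\item $G_0$ is embedded in a surface of Euler genus at most $\alpha$. There are closed discs $\Delta_1,\dots,\Delta_r$ with disjoint interiors, such that $\Delta_i$ meets $G_0$ exactly in $\Omega_i$, which lies on the boundary of $\Delta_i$.
\item At most $\alpha$ of $G_1,\dots,G_r$ are \defn{vortices}. The others are \defn{flaps}, and satisfy $\abs{\Omega_i}\leq3$. If $G_i$ is a vortex and $u_1,\dots,u_t$ are the vertices of $\Omega_i$ in order around $\Delta_i$, then $G_i$ has a path-decomposition $(B_1,\dots,B_t)$ with $u_j\in B_j$ and $\abs{B_j\cap B_{j+1}}\leq\alpha$ for all $j$.
\item If $B$ is the vertex set of a flap or a bag of a vortex, then $\abs{W\cap(B\cup Z)}<\theta$.
\end{enumerate}
\end{thm}

Property (iv) is usually expressed by saying that the near-embedding is central to the tangle of $W$: no flap or vortex contains a large side of the tangle induced on $G-Z$. This implies (iv), since $B\cup Z$ is one side of a separation of order at most $3\alpha+1$ whose separator contains $Z$.

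\begin{lem}\label{Chart}
Let $H,\alpha,\theta$ be as in Theorem~\ref{Structure}. There is an integer $c\geq1$, depending only on $H$, such that the following holds. Given an $H$-minor-free graph $G$ and a $\theta$-linked set $W$, one can compute in polynomial time a connected graph $\Gamma$ cellularly embedded in a surface of Euler genus at most $\alpha$, a choice of geodesics for $\Gamma$, and a map $\phi\colon E(G)\to E(\Gamma)$, such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\tw(\Gamma)\leq\max\{\tw(G),2\}+\alpha$;
\item $\phi^{-1}(e)$ is $W$-small for every edge $e$ of $\Gamma$; and
\item for every $q\geq1$ and all $18q$-polygons $X,Y$ of $\Gamma$,
\[
\abs{\partial\phi^{-1}(X)\cup\partial\phi^{-1}(Y)}\leq\abs{\partial X\cup\partial Y}+cq.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Apply Theorem~\ref{Structure}, and define \defn{cells} as follows. Each vertex of $G_0$ is a cell, and so is each edge of $G_0$ with its ends. A flap $G_i$ is a cell if some component of $G_i-\Omega_i$ has three neighbours in $\Omega_i$. Every other flap $G_i$ is divided into cells: one for each edge with both ends in $\Omega_i$, and one for each component of $G_i-\Omega_i$ together with its incident edges in $G_i$ and their ends. A \defn{part} is a cell or a vortex. The parts cover $V(G-Z)$ and partition $E(G-Z)$, and each vertex of $G-Z$ outside $G_0$ is in exactly one part.

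Start with the vertex set of $G_0$. For each part $Q$, add a new vertex $z_Q$, its \defn{hub}, adjacent to the vertices of $V(Q)\cap V(G_0)$. This graph embeds in the surface, using the discs and the edges of $G_0$. (Each cell of a divided flap has at most two of the at most three vertices in $\Omega_i$, so their hubs fit in $\Delta_i$ without crossings.) The induced cellular embeddings of the components have total Euler genus at most $\alpha$. Add one more vertex, adjacent to one vertex of each component, chosen in $G_0$ unless the component is an isolated hub. Let $\Gamma$ be the resulting graph. The new edges are cut-edges, so $\Gamma$ has a cellular embedding of Euler genus at most $\alpha$ in which the order of the edges around each vortex hub is unchanged. No two hubs are adjacent, and each cell hub has degree $1$, $2$ or $3$.

For (a), delete the at most $\alpha$ vortex hubs. Then delete the added vertex and the hubs of degree at most $1$, suppress the hubs of degree $2$, and remove parallel edges. These last operations do not change $\max\{\tw,2\}$. The result is a minor of $G$. Indeed, a cell with exactly two vertices in $G_0$ contains a path between them, and a cell with three has a connected subgraph outside $G_0$ adjacent to all three.

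Now assign each edge of $G$ to a part $Q$ such that both its ends are in $V(Q)\cup Z$, where an edge of $G-Z$ is assigned to the part that contains it. If $Q$ is a cell, let $\phi$ map all edges assigned to $Q$ to one fixed edge at $z_Q$. If $Q$ is a vortex, let $\phi$ map each edge assigned to $Q$ to some $z_Qu_j$ such that both its ends are in $B_j\cup Z$.

Consider a non-empty set $\phi^{-1}(e)$. If $e$ is incident with the hub of a cell $Q$, then the boundary of this set lies in $Z\cup(V(Q)\cap V(G_0))$. If $e=z_Qu_j$ for a vortex $Q$, then the boundary lies in $Z\cup\{u_j\}\cup(B_{j-1}\cap B_j)\cup(B_j\cap B_{j+1})$, where $B_0=B_{t+1}=\emptyset$. In both cases it has size at most $3\alpha+1<\theta$. Property (iv) now gives (b); for cells inside $G_0$, use $\alpha+2<\theta$ instead.

\begin{claim}\label{Hubs}
The geodesics of $\Gamma$ can be chosen so that each uses at most $\beta\coloneqq2+\alpha2^{\alpha+1}$ corners at hubs.
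\end{claim}

\begin{proof}
Suppose that a shortest walk of some type passes through a cell hub $z$, using corners $a$ and $a'$. These are distinct, as the walk is shortest. Since $z$ has degree at most $3$, they lie on the two sides of one edge $e=zu$. Let $b$ and $b'$ be the corners at $u$ on the same two sides of $e$. Then $\{a\}+\{a'\}+\{b\}+\{b'\}=d\{e\}$. So replacing $a,a'$ by $b,b'$ preserves the type and the length of the walk, and replaces $z$ by the non-hub $u$. Thus we may assume that cell hubs occur only at the ends of geodesics.

A shortest walk of a given type visits each node at most $2^\alpha$ times. Otherwise two of the visits have the same value of $\eta$ on the preceding part of the walk, and the portion between them can be removed. There are at most $\alpha$ vortex hubs, and each visit uses at most two corners. The claim follows.
\end{proof}

For $X\subseteq E(\Gamma)$, let $N(X)$ be the union of the following sets:
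\begin{itemize}
\item $V(Q)\cap V(G_0)$, for each cell $Q$ with $z_Q\in\partial X$; and
\item $B_j\cap B_{j+1}$, for each vortex $Q$ and each $j<t$ such that exactly one of $z_Qu_j$ and $z_Qu_{j+1}$ is in $X$.
\end{itemize}
Each of these sets has size at most $\alpha$ and can be charged to its own corner of $dX$ at a hub. By Claim~\ref{Hubs}, $\abs{N(X)}\leq18q\alpha\beta$ if $X$ is an $18q$-polygon.

We claim that $\partial\phi^{-1}(X)\subseteq\partial X\cup Z\cup N(X)$. Let $v$ be a vertex of $G$ outside the right-hand side, and let $Q$ be a part containing $v$. The edges at $v$ assigned to $Q$ are all mapped to the same side, $X$ or $\co X$. This is clear for a cell. For a vortex, it holds because the bags containing $v$ are consecutive and $v\notin N(X)$. If $v\notin V(G_0)$, then $Q$ is unique and we are done. If $v\in V(G_0)$, then, again since $v\notin N(X)$, this side is the one that contains $z_Qv$. As $v\notin\partial X$, it is the same side for every $Q$. So $v\notin\partial\phi^{-1}(X)$.

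Hence (c) holds with $c\coloneqq\alpha+36\alpha\beta$.
\end{proof}

\subsection{The Approximation Scheme}

\MinorScheme*

\begin{proof}
Let $\alpha,\theta,c$ be as in Lemma~\ref{Chart}. Let $q\coloneqq\max\{\alpha,4,\ceil{49/\epsilon}\}$ and $w_0\coloneqq q\max\{cq,\theta\}$. We may assume that $G$ is connected and, by Bodlaender's algorithm~\cite{Bodlaender96}, that $w\coloneqq\tw(G)\geq w_0$.

List all $\theta$-linked sets $W$, and apply Lemma~\ref{Chart} to each, obtaining $\Gamma_W$ and $\phi_W$. Let $\FF$ be the smallest family in $G$ that contains $\phi_W^{-1}(X)$ for every $W$ and every $18q$-polygon $X$ of $\Gamma_W$. Since $\theta$ and $q$ are constants, $\FF$ can be listed in polynomial time.

For $k=w_0,w_0+1,\dots$, let $\ell\coloneqq\ceil{k/q}$, so that $\ell\geq\max\{cq,\theta\}$. Run the algorithm of Lemma~\ref{Locate} with $p=k+16\ell$ and $s=4\ell$. Stop when it returns a tree-decomposition.

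Suppose that for some $k$ it returns a refuge $\II$, and let $W$ be the accompanying $\theta$-linked set. Let $\II'$ consist of the $18q$-polygons $X$ of $\Gamma_W$ with $\phi_W^{-1}(X)\in\II$. Taking preimages preserves sums and complements, and sends $E(\Gamma_W)$ to $E(G)$. So $\II'$ satisfies (R1). It satisfies (R2) by Lemma~\ref{Chart}(b). Since $cq\leq\ell$, Lemma~\ref{Chart}(c) shows that it satisfies (R3) and (R4) with parameters $(k+3\ell,3\ell)$. By Theorem~\ref{Lower} and Lemma~\ref{Chart}(a),
\[
k\leq\tw(\Gamma_W)\leq w+\alpha.
\]
Hence the algorithm stops with $k\leq w+\alpha+1$. Since $\alpha\leq q\leq w/q$, we have $\ell\leq w/q+2\leq2w/q$. The width of the tree-decomposition is therefore at most
\[
k+24\ell-1\leq w+\alpha+48w/q\leq w+49w/q\leq(1+\epsilon)w.\qedhere
\]
\end{proof}

A running time polynomial in both $n$ and $1/\epsilon$ would determine treewidth exactly. We finish with an intermediate question:
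\begin{quote}
Can the treewidth of an $n$-vertex planar graph be approximated within a factor of $1+\epsilon$ in time $f(\epsilon)\,n^{\OO(1)}$?
\end{quote}

\end{document}
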